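\documentclass[11pt,a4paper]{amsart}
\usepackage[left=2.5cm,right=2.5cm,top=2.5cm,bottom=3cm,includeheadfoot]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Hev}{H^{\operatorname{even}}}
\newcommand{\QH}{\operatorname{QH}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\pt}{\operatorname{pt}}
\newcommand{\GL}{\operatorname{GL}}
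\newcommand{\bp}{\mathbf{p}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}

\begin{document}
\title[Isolated fixed points and semisimple quantum cohomology]{Hamiltonian $S^1$-manifolds with isolated fixed points have semisimple quantum cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let the circle act on a compact symplectic manifold $(M,\omega)$ in a Hamiltonian fashion. We prove that, at a generic point, the even big quantum cohomology of $M$ is a product of algebras indexed by the fixed components, each of the same dimension as the even cohomology of its component. In particular, it is semisimple if the fixed points are isolated. This applies to every flag variety $G/P$, and also to manifolds with no invariant K\"ahler structure, such as complexity one spaces with isolated fixed points and non-trivial paintings. As corollaries, all these manifolds are symplectically rationally connected, have finite Hofer-Zehnder capacity, and carry Calabi quasimorphisms. For a smooth projective variety with a $\C^\times$-action, we show more generally that semisimplicity passes from the fixed set to the variety.
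\end{abstract}

\subjclass[2020]{Primary 53D45; Secondary 53D20, 14N35}
\maketitle

\section{Introduction}

Throughout, $(M,\omega)$ is a compact, connected symplectic manifold of positive dimension, and cohomology has complex coefficients. A circle action on $M$, generated by a vector field $\zeta$, is \textbf{Hamiltonian} if $\iota_\zeta\omega$ is exact. We then call $M$ a \textbf{Hamiltonian $\mathbf{S^1}$-manifold}, and we call the components of $M^{S^1}$ its \textbf{fixed components}.

The genus zero Gromov-Witten invariants of $M$ deform the cup product on $\Hev(M)$ into the \textbf{big quantum product} $*_t$, which is commutative and associative and depends on a formal parameter $t\in\Hev(M)$. At the generic value of $t$ we obtain an algebra over an algebraically closed field. We call it the \textbf{generic quantum cohomology} and denote it by $\QH(M)$; see Definition~\ref{def:QH}. It is a product of local algebras, and their dimensions form a partition $\bp(M)$ of $\dim \Hev(M)$, the \textbf{type} of $M$. We say that $M$ is \textbf{semisimple} if $\QH(M)$ is a product of fields, that is, if $\bp(M)=(1,\dots,1)$.

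Suppose that the fixed points are isolated. If $M$ has an invariant K\"ahler structure, then it is a rational projective variety, paved by affine spaces \cite{BB,CS}. However, Tolman \cite{Tolman} and Woodward \cite{Woodward} found Hamiltonian torus actions with isolated fixed points and no invariant K\"ahler structure. Recently, Charton, Kessler, and Tolman \cite{CKT} explained this phenomenon in complexity one: a K\"ahler complexity one space must have a trivial painting. Thus one cannot study Hamiltonian actions by passing to an invariant complex structure. It is natural to ask instead whether their holomorphic curves still behave like those on a rational variety. The basic result in this direction is McDuff's theorem that a non-trivial Hamiltonian circle action forces $M$ to be uniruled \cite{McDuffUniruled}.

Semisimplicity is much stronger than uniruledness. It determines the invariants of all genera from those of genus zero \cite{Teleman}, it has consequences in Hamiltonian dynamics \cite{EP,Usher,FOOO}, and for Fano varieties Dubrovin conjectured that it is equivalent to the existence of a full exceptional collection \cite{Dubrovin}. It is known for toric manifolds, by mirror symmetry \cite{IritaniToric}, and it is preserved by blowing up points \cite{Bayer}. It has been conjectured for all flag varieties $G/P$ and proved for several families, including the (co)minuscule and the coadjoint varieties \cite{CMP,GMS,PS}. To our knowledge, the general case of $G/P$ was open. Our main theorem is the following.

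\begin{theorem}\label{MainThm}
Let $M$ be a compact, connected Hamiltonian $S^1$-manifold with fixed components $F_1,\dots,F_r$. There is an isomorphism of algebras
$$\QH(M)\simeq \mathcal A_1\times\dots\times \mathcal A_r, \qquad\text{where } \dim \mathcal A_i=\dim \Hev(F_i).$$
In particular, if the fixed points are isolated then $M$ is semisimple.
\end{theorem}

\begin{remark}
A torus has the same fixed set as a generic circle in it, so Theorem~\ref{MainThm} applies to Hamiltonian torus actions of any complexity. Hence all Hamiltonian GKM manifolds are semisimple, and so are all complexity one spaces with isolated fixed points, whatever their paintings. It is essential to let $t$ vary. The small quantum cohomology fails to be semisimple for the isotropic Grassmannian $IG(2,6)$ and for a monotone toric manifold of dimension eight \cite{GMS,OT}.
\end{remark}

A maximal torus of $G$ has finitely many fixed points on $G/P$, and on any smooth projective spherical $G$-variety. Therefore we obtain the following.

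\begin{corollary}\label{cor:GP}
Every smooth projective variety with a torus action with finitely many fixed points is semisimple. This includes every flag variety $G/P$ and every smooth projective spherical variety.
\end{corollary}

Theorem~\ref{MainThm} also has consequences that do not mention the quantum product. Let $\pt$ be the Poincar\'e dual of a point. We say that $M$ is \textbf{symplectically rationally connected} if some genus zero invariant $\langle \pt,\pt,\alpha_3,\dots,\alpha_n\rangle_A$ is non-zero.

\begin{corollary}\label{cor:RC}
A compact, connected Hamiltonian $S^1$-manifold with isolated fixed points is symplectically rationally connected and has finite Hofer-Zehnder capacity.
\end{corollary}

\begin{corollary}\label{cor:QM}
If a compact, connected Hamiltonian $S^1$-manifold has at least one isolated fixed point, then the universal cover of $\operatorname{Ham}(M,\omega)$ admits a Calabi quasimorphism.
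\end{corollary}

For projective varieties we can say more about the factors $\mathcal A_i$. A partition $\bp$ \textbf{refines} a partition $\mathbf q$ if its parts can be divided into groups whose sums are the parts of $\mathbf q$.

\begin{theorem}\label{ProjThm}
Let $\C^\times$ act on a smooth projective variety $M$ with fixed components $F_1,\dots,F_r$. Then $\bp(M)$ refines the union of $\bp(F_1),\dots,\bp(F_r)$. In particular, if every fixed component is semisimple then so is $M$.
\end{theorem}

This settles the question for the manifolds studied in \cite{CKT}. Recall that the \textbf{genus} of a complexity one space is the genus of its two-dimensional reduced spaces.

\begin{corollary}\label{cor:one}
A compact, connected K\"ahler complexity one Hamiltonian torus manifold is semisimple exactly if it has genus zero.
\end{corollary}

We do not address the converse to the theorem of \cite{CKT}, which is asked there. We also leave the following question open.

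\begin{question}
Is $\bp(M)$ equal to the union of the types of the fixed components for every compact Hamiltonian $S^1$-manifold?
\end{question}

Here is the idea of the proof. When the fixed points are isolated, the \emph{equivariant} quantum cohomology is semisimple for non-zero values of the equivariant parameter $x$, because the equivariant cup product already is. The difficulty is that this property could be lost at $x=0$. We show that, as far as the spectrum of the algebra is concerned, changing $x$ is the same as moving $t$ along a vector field, namely the logarithm of the Seidel element. Since the Seidel element is invertible at $x=0$, this vector field has no pole there. Hence the generic type does not change at $x=0$.

The ingredients come from earlier work. The Seidel element and its invertibility are due to Seidel, Lalonde-McDuff-Polterovich, and McDuff \cite{Seidel,LMP,McDuffFib}. Proposition~\ref{prop:shift} is a symplectic version of the first order part of the commutation relation between shift operators and the quantum connection, due to Okounkov-Pandharipande, Braverman-Maulik-Okounkov and, for the big product, Iritani \cite{OP,BMO,IritaniShift}. Iritani and Koto used shift operators to decompose the quantum cohomology of projective bundles and blowups \cite{IK,IritaniBlowup}. The use of flows that preserve the spectrum is in the spirit of \cite{HMT}. The new step is Proposition~\ref{prop:transport}, which combines these to control the non-equivariant limit.

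The paper is organized as follows. Section~\ref{sec:QH} lists the properties of Gromov-Witten invariants that we use and expresses the type by polynomial equations. In Section~\ref{sec:fib} we study bundles with fiber $M$ over products of spheres, which stand in for equivariant quantum cohomology. In Section~\ref{sec:transport} we show that the equations persist on these bundles. Sections~\ref{sec:proof} and~\ref{sec:proj} contain the proofs of Theorems~\ref{MainThm} and~\ref{ProjThm} and of their corollaries.

\section{Quantum cohomology}\label{sec:QH}

In this section, we collect the facts about Gromov-Witten invariants and finite-dimensional algebras on which the proof rests.

Let $\Lambda$ be the field of series $\sum_i c_iT^{\lambda_i}$ with $c_i\in\C$, $\lambda_i\in\R$, and $\lambda_i\to\infty$. It is algebraically closed. Let $\Lambda_0$ be the subring of series with all $\lambda_i\geq0$, and let $\Lambda_+\subset\Lambda_0$ be the ideal of series with all $\lambda_i>0$.

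Given a compact symplectic manifold $(X,\Omega)$ and $A\in H_2(X;\Z)/\text{torsion}$, denote the genus zero Gromov-Witten invariants by $\langle\alpha_1,\dots,\alpha_n\rangle^X_A$. They are multilinear, and symmetric on even classes. Given a formal parameter $t\in\Hev(X)$, the big quantum product is defined by
\begin{equation}\label{eq:product}
\int_X(\alpha*_t\beta)\,\gamma=\sum_{A}\sum_{n\geq0}\frac{T^{\Omega(A)}}{n!}\langle\alpha,\beta,\gamma,\underbrace{t,\dots,t}_{n}\rangle^X_A .
\end{equation}
We use the following standard properties; see \cite{FO,Hirschi}, and \cite{Behrend} in the projective case.

\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} Fix any compatible almost complex structure. The invariants in class $A$ vanish unless $A$ is represented by a stable map. In particular, only finitely many classes of bounded area contribute, and $\Omega(A)>0$ for those with $A\neq0$.
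\item\label{G2} $\langle\alpha,\beta,\gamma\rangle_0=\int_X\alpha\beta\gamma$, and the invariants in class $0$ with $n\geq4$ vanish.
\item\label{G3} If $\delta\in H^2(X)$, and if $A\neq0$ or $n\geq3$, then $\langle\delta,\alpha_1,\dots,\alpha_n\rangle_A=\delta(A)\langle\alpha_1,\dots,\alpha_n\rangle_A$.
\item\label{G4} The product $*_t$ is graded commutative and associative, with unit $1$. These identities hold separately in each class $A$.
\end{enumerate}

Next, let $\pi\colon E\to S^2$ be a Hamiltonian fibration with fiber $\iota\colon X\hookrightarrow E$. Give $E$ a symplectic form $\Omega$ that is the sum of a coupling form and an area form on $S^2$, and that has a compatible almost complex structure for which $\pi$ is holomorphic. We need two more properties.

\begin{enumerate}[label=(G\arabic*),resume]
\item\label{G5} If $\pi_*A=0$ and $n\geq 3$, then
$$\langle\iota_*\alpha,\beta_2,\dots,\beta_n\rangle^E_A=\sum_{\iota_*B=A}\langle\alpha,\iota^*\beta_2,\dots,\iota^*\beta_n\rangle^X_B.$$
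\item\label{G6} The \textbf{Seidel operator} $\Psi$ on $\Hev(X)\otimes\Lambda$, defined by
$$\int_X\Psi(\alpha)\,\beta=\sum_{\pi_*A=[S^2]}T^{\Omega(A)}\langle\iota_*\alpha,\iota_*\beta\rangle^E_A,$$
is invertible.
\end{enumerate}

Property \ref{G6} is proved in \cite{Seidel,LMP}, and for all compact symplectic manifolds in \cite{McDuffFib}. Property \ref{G5} is stated in \cite[Proposition 1.6]{McDuffFib} for $n=3$, and its proof does not depend on $n$: a stable map in class $A$ lies in a fiber, so those whose first marked point lies in $X$ are the stable maps to $X$, with the same obstructions. In the projective case it is the base change property of the virtual class. As usual, for general symplectic manifolds these properties rely on virtual fundamental classes. Our proof of Theorem~\ref{MainThm} is valid for any construction of the invariants that satisfies \ref{G1}--\ref{G6}.

\begin{definition}\label{def:QH}
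Let $N=\dim\Hev(M)$. Fix a homogeneous basis $\phi_1=1,\phi_2,\dots,\phi_N$ of $\Hev(M)$, and write $t=\sum_a t^a\phi_a$ and $\partial_a=\partial/\partial t^a$. By \ref{G1}, the structure constants of $*_t$ lie in $\Lambda_0[[t]]=\Lambda_0[[t^1,\dots,t^N]]$. The \textbf{generic quantum cohomology} is $\QH(M)=(\Hev(M)\otimes\mathbb K,*_t)$, where $\mathbb K$ is an algebraic closure of the fraction field of $\Lambda[[t]]$.
\end{definition}

We now express the type by polynomial equations. Let $\mathcal P$ be the vector space of tuples $(P_1,\dots,P_N)$, where $P_j$ is a homogeneous complex polynomial of degree $j$ in $\xi=(\xi^1,\dots,\xi^N)$. The group $\GL_N$ acts on $\mathcal P$ by linear substitutions in $\xi$. Given a partition $\bp=(n_1,\dots,n_s)$ of $N$, define
$$Z_\bp:=\Big\{\Big(\sum_{i=1}^s n_i\,u_i(\xi)^j\Big)_{j=1}^N \ \Big|\ u_1,\dots,u_s\text{ are linear forms}\Big\}\subseteq\mathcal P.$$

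\begin{definition}
Let $\cO$ be a commutative $\C$-algebra. Consider a commutative unital $\cO$-algebra with a basis of $N$ elements, and let $C_1,\dots,C_N$ be the matrices of multiplication by these elements. Set $C(\xi)=\sum_a\xi^aC_a$. The \textbf{power sums} of the algebra are
$$P:=\big(\tr C(\xi)^j\big)_{j=1}^N\in\mathcal P\otimes\cO .$$
We say that $P$ \textbf{lies on} a closed subvariety $Z\subseteq\mathcal P$ if $f(P)=0$ for every polynomial $f$ that vanishes on $Z$.
\end{definition}

This condition is preserved by homomorphisms of $\C$-algebras $\cO\to\cO'$. If $Z$ is $\GL_N$-invariant, it does not depend on the basis. If $\cO$ is an algebraically closed field, the \textbf{type} of the algebra is the partition formed by the dimensions of its local factors.

\begin{lemma}\label{lem:Z}
The set $Z_\bp$ is a closed $\GL_N$-invariant subvariety of $\mathcal P$. The power sums of an $N$-dimensional commutative algebra over an algebraically closed field containing $\C$ lie on $Z_\bp$ exactly if $\bp$ refines the type of the algebra.
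\end{lemma}

\begin{proof}
By Newton's identities, the coefficients of $\prod_i(\lambda-u_i(\xi))^{n_i}$ are polynomials in the sums $\sum_i n_iu_i(\xi)^j$ with $j\leq N$, and conversely. Taking $\xi$ to be a coordinate vector, we see that the coefficients of the $u_i$ are integral over the coordinate ring of $\mathcal P$. Hence the map that defines $Z_\bp$ is finite. So its image is closed, and it maps onto the points of $Z_\bp$ over every algebraically closed field containing $\C$. Invariance is clear.

If an algebra has local factors of dimensions $m_l$, with characters $\chi_l$, then $\det(\lambda-C(\xi))=\prod_l(\lambda-\chi_l(\xi))^{m_l}$, and the linear forms $\chi_l$ are distinct. Its power sums lie on $Z_\bp$ exactly if this polynomial can be written as $\prod_i(\lambda-u_i(\xi))^{n_i}$. The claim follows from unique factorization.
\end{proof}

\section{Bundles over products of spheres}\label{sec:fib}

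In this section, we deform the quantum product of $M$ in the direction of the equivariant parameter and compute the derivative of this deformation. Fix a Hamiltonian circle action on $M$.

For $k\geq0$, let $x_1,\dots,x_k\in H^2((S^2)^k)$ be the pull-backs of the positive generator of $H^2(S^2;\Z)$. Let $\mathcal Q_k\to(S^2)^k$ be the principal circle bundle with first Chern class $x_1+\dots+x_k$, and set
$$E_k:=\mathcal Q_k\times_{S^1}M .$$
Choose a connection whose curvature is a multiple of the sum of the area forms. Let $\Omega$ be the sum of the resulting coupling form on $E_k$ and a large multiple, independent of $k$, of the sum of the area forms. Then $\Omega$ is symplectic. An invariant compatible almost complex structure on $M$ and the complex structure on the base determine an $\Omega$-compatible almost complex structure on $E_k$, for which the projection to the base is holomorphic. The projection to each sphere is a fibration as in Section~\ref{sec:QH}, with fiber $E_{k-1}$, and $x_i$ is Poincar\'e dual to the fiber of the $i$'th projection. Moreover, $E_0=M$.

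By \cite{Kirwan}, the equivariant cohomology $H^*_{S^1}(M)$ is a free module over $H^*_{S^1}(\text{point})=\C[x]$, and its quotient by $x$ is $H^*(M)$. Lift $\phi_1=1,\dots,\phi_N$ to a homogeneous basis of $\Hev_{S^1}(M)$, denoted by the same letters. Let $K_a(x)$ be the matrix of cup product with $\phi_a$ in this basis. By the Leray-Hirsch theorem, the pull-backs of the $\phi_a$ form a basis of $\Hev(E_k)$ over
$$R_k:=\C[x_1,\dots,x_k]/(x_1^2,\dots,x_k^2),$$
and $x$ pulls back to $x_1+\dots+x_k$. Set $\cO_k:=R_k\otimes\Lambda[[t]]$. This is a Noetherian local ring with residue field $\Lambda$.

Consider the big quantum product of $E_k$ at the point $t=\sum_at^a\phi_a$, and multiply the term of class $A$ in \eqref{eq:product} by $\prod_iq_i^{x_i(A)}$, where the $q_i$ are formal variables. By \ref{G1}, only non-negative powers occur. Let $\mathbf C_a$ and $\mathbf X_i$ be the operators of quantum multiplication by $\phi_a$ and $x_i$. By \ref{G4}, they all commute. The symmetry of the invariants, together with \ref{G2} and \ref{G3}, gives
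\begin{equation}\label{eq:flat}
\partial_a\mathbf C_b=\partial_b\mathbf C_a,\qquad
q_i\frac{\partial\mathbf C_a}{\partial q_i}=\partial_a\mathbf X_i,\qquad
\mathbf X_i\equiv x_i \pmod{q_i},
\end{equation}
where $x_i$ acts by cup product. Let $C^{(k)}_a$ be the value of $\mathbf C_a$ at $q_1=\dots=q_k=0$. It commutes with every $x_i$, and so we may view it as an $N\times N$ matrix over $\cO_k$.

\begin{lemma}\label{lem:C}
The matrices $C^{(k)}_a$ are the multiplication matrices of a commutative $\cO_k$-algebra with basis $\phi_1,\dots,\phi_N$ and unit $\phi_1$. Moreover:
\begin{enumerate}
\item $\partial_aC^{(k)}_b=\partial_bC^{(k)}_a$.
\item $C^{(0)}_a$ is the matrix of $\phi_a*_t$ on $\Hev(M)$, and $C^{(k)}_a\equiv C^{(k-1)}_a \pmod{x_k}$ for $k\geq1$.
\item $C^{(k)}_a$ has entries in $R_k\otimes\Lambda_0[[t]]$, and reduces to $K_a(x_1+\dots+x_k)$ modulo $\Lambda_+$.
\end{enumerate}
\end{lemma}

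\begin{proof}
The first claim and (1) follow from \ref{G4} and \eqref{eq:flat}. Let $\iota\colon E_{k-1}\to E_k$ be the fiber of the last projection. By \ref{G5}, at $q_k=0$ the classes $\iota^*(\phi_a*_t\beta)$ and $\phi_a*_t\iota^*\beta$ pair in the same way with every class on $E_{k-1}$. Since $\iota^*$ is reduction modulo $x_k$, this proves (2). Finally, (3) follows from \ref{G1} and \ref{G2}.
\end{proof}

By Lemma~\ref{lem:C}, for $k\geq1$ we can write
\begin{equation}\label{eq:D}
C^{(k)}_a=C_a+x_kD_a,
\end{equation}
where $C_a:=C^{(k-1)}_a$ and $D_a$ are matrices over $\cO_{k-1}$. The next proposition computes $D_a$ up to a commutator.

\begin{proposition}\label{prop:shift}
Fix $k\geq1$. There exist matrices $S$ and $B$ over $\cO_{k-1}$ such that $S$ is invertible, $S$ commutes with every $C_a$, and
$$D_a=S^{-1}\partial_aS+[C_a,B]\qquad\text{for all }a.$$
\end{proposition}

\begin{proof}
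Work modulo $q_1,\dots,q_{k-1}$ and $q_k^2$. By \eqref{eq:flat}, there is an operator $Y$ such that
$$\mathbf X_k=x_k+q_kY,\qquad \mathbf C_a=C^{(k)}_a+q_k\,\partial_aY,\qquad \mathbf X_j=x_j\quad\text{for } j<k .$$
Since $\mathbf X_k$ commutes with $\mathbf X_j$, the operator $Y$ is $\cO_{k-1}$-linear. The coefficient of $q_k$ in the equation $[\mathbf C_a,\mathbf X_k]=0$ is
\begin{equation}\label{eq:comm}
[C^{(k)}_a,Y]=[x_k,\partial_aY].
\end{equation}
In the basis $\phi_1,\dots,\phi_N,x_k\phi_1,\dots,x_k\phi_N$ over $\cO_{k-1}$, write
$$x_k=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad
C^{(k)}_a=\begin{pmatrix}C_a&0\\D_a&C_a\end{pmatrix},\qquad
Y=\begin{pmatrix}Y_0&S\\ *&*\end{pmatrix}.$$
The two blocks in the top row of \eqref{eq:comm} are
\begin{equation}\label{eq:blocks}
[C_a,Y_0]-SD_a=-\partial_aS\qquad\text{and}\qquad [C_a,S]=0 .
\end{equation}

We claim that $S$ is invertible. It is enough to show that its reduction $\overline S$ modulo the maximal ideal $(t^1,\dots,t^N,x_1,\dots,x_{k-1})$ of $\cO_{k-1}$ is invertible. By the definition of $S$, the class $\overline S\phi_a$ is the restriction to $M$ of $Y(x_k\phi_a)$ at $t=0$. Hence
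$$\int_M(\overline S\phi_a)\,\phi_b=\sum_AT^{\Omega(A)}\,\langle x_k,\ x_k\phi_a,\ x_1\cdots x_k\phi_b\rangle^{E_k}_A,$$
where the sum is over the classes with $x_k(A)=1$ and $x_j(A)=0$ for all $j<k$. Apply \ref{G5} to the projections to the first $k-1$ spheres, one at a time. Then remove the first insertion using \ref{G3}. The sum becomes
$$\sum_{\pi_*A=[S^2]}T^{\Omega(A)}\langle\iota_*\phi_a,\iota_*\phi_b\rangle^{E_1}_A,$$
where now $\iota\colon M\to E_1$ is the fiber. Thus $\overline S$ is the Seidel operator of $E_1$, which is invertible by \ref{G6}.

The proposition now follows from \eqref{eq:blocks}, with $B=S^{-1}Y_0$.
\end{proof}

\begin{example}
Let $M=S^2$, and let $\phi_2$ be the equivariant class of one of the poles. With a suitable sign for $x$, the equivariant quantum product satisfies $\phi_2*\phi_2=x\phi_2+T^{\omega(M)}e^{t^2}$, where $t^2$ is the coordinate of $\phi_2$. Differentiating this relation shows that each eigenvalue $u$ of $\phi_2*$ satisfies
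$$\frac{\partial u}{\partial x}=\frac{u}{2u-x}=\partial_2\log(u-x).$$
This is the effect of Proposition~\ref{prop:shift} on eigenvalues. The right hand side is regular at $x=0$ because $\phi_2$ is invertible in the quantum cohomology of $S^2$.
\end{example}

\section{The power sums of the bundles}\label{sec:transport}

In this section, we show that invariant equations satisfied by the quantum product of $M$ are also satisfied by all of its deformations. Let $P^{(k)}\in\mathcal P\otimes\cO_k$ be the power sums of the algebra in Lemma~\ref{lem:C}.

We first replace the Seidel operator by an approximate logarithm. Fix $k\geq1$, keep the notation \eqref{eq:D}, and let $\fm$ be the maximal ideal of $\cO_{k-1}$.

\begin{lemma}\label{lem:log}
For every $n\geq1$ there exist $v^1,\dots,v^N\in\cO_{k-1}$ with the following property. If $G$ is an $\cO_{k-1}$-linear combination of products of the matrices $C_1,\dots,C_N$, then
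$$\tr(GD_a)\equiv\sum_c v^c\tr(G\,\partial_cC_a)+\sum_c(\partial_av^c)\tr(GC_c)\pmod{\fm^n}\qquad\text{for all }a.$$
\end{lemma}

\begin{proof}
Let $S$ and $B$ be as in Proposition~\ref{prop:shift}. Since $G$ commutes with $C_a$, we have $\tr(G[C_a,B])=0$. Hence
\begin{equation}\label{eq:trD}
\tr(GD_a)=\tr(GS^{-1}\partial_aS).
\end{equation}

Let $\chi\in\Lambda[\lambda]$ be the characteristic polynomial of $S$ modulo $\fm$. Then $\chi(0)\neq0$, and the entries of $\chi(S)$ lie in $\fm$. Since $\lambda$ is invertible modulo $\chi^n$ and $\Lambda$ has characteristic zero, there is a polynomial $\ell\in\Lambda[\lambda]$ with $\lambda\,\ell'(\lambda)\equiv1\pmod{\chi^n}$. It follows that $\ell'(S)\equiv S^{-1}\pmod{\fm^n}$. Set $L:=\ell(S)$. Since $G$ commutes with $S$, the cyclic invariance of the trace gives
\begin{equation}\label{eq:trL}
\tr(G\,\partial_aL)=\tr(G\,\ell'(S)\,\partial_aS)\equiv\tr(GS^{-1}\partial_aS)\pmod{\fm^n}.
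\end{equation}

Define $v^c$ by $L\phi_1=\sum_cv^c\phi_c$. Since $L$ commutes with every $C_a$,
$$L\phi_a=LC_a\phi_1=C_aL\phi_1=\sum_cv^cC_a\phi_c=\sum_cv^cC_c\phi_a .$$
Thus $L=\sum_cv^cC_c$. By Lemma~\ref{lem:C}(1),
$$\partial_aL=\sum_cv^c\,\partial_cC_a+\sum_c(\partial_av^c)\,C_c .$$
Together with \eqref{eq:trD} and \eqref{eq:trL}, this proves the claim.
\end{proof}

We can now prove the main proposition.

\begin{proposition}\label{prop:transport}
Let $Z\subseteq\mathcal P$ be a closed $\GL_N$-invariant subvariety. If $P^{(0)}$ lies on $Z$, then $P^{(k)}$ lies on $Z$ for every $k$.
\end{proposition}

\begin{proof}
We argue by induction on $k$. Assume that $P:=P^{(k-1)}$ lies on $Z$. By \eqref{eq:D},
$$P^{(k)}=P+x_k\dot P,\qquad\text{where}\quad \dot P_j=j\sum_a\xi^a\tr\big(C(\xi)^{j-1}D_a\big).$$
Let $f$ be a polynomial that vanishes on $Z$. Since $x_k^2=0$ and $f(P)=0$, we have $f(P^{(k)})=x_k\,df_P(\dot P)$. So we must show that $df_P(\dot P)=0$.

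Fix $n$, and let $v^1,\dots,v^N$ be as in Lemma~\ref{lem:log}. Apply that lemma to each coefficient of the matrix polynomial $C(\xi)^{j-1}$. We obtain
\begin{equation}\label{eq:Pdot}
\dot P\equiv\sum_cv^c\,\partial_cP+\sum_{a,c}(\partial_av^c)\ \xi^a\frac{\partial P}{\partial\xi^c}\pmod{\fm^n}.
\end{equation}
By the chain rule, $df_P(\partial_cP)=\partial_c(f(P))=0$. The linear operator $\xi^a\,\partial/\partial\xi^c$ on $\mathcal P$ is the action of an element of the Lie algebra of $\GL_N$. Since $Z$ is invariant, the derivative of $f$ along the corresponding vector field is another polynomial that vanishes on $Z$. Because $P$ lies on $Z$, this gives $df_P(\xi^a\,\partial P/\partial\xi^c)=0$.

Therefore \eqref{eq:Pdot} implies that $df_P(\dot P)\in\fm^n$. This holds for every $n$, and $\bigcap_n\fm^n=0$. Hence $df_P(\dot P)=0$.
\end{proof}

\section{Proof of Theorem~\ref{MainThm}}\label{sec:proof}

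In this section, we compare the type of $M$ with that of its equivariant cohomology ring, and then deduce Corollaries~\ref{cor:RC} and~\ref{cor:QM}.

\begin{proof}[Proof of Theorem~\ref{MainThm}]
Let $Z:=Z_{\bp(M)}$, and let $f$ be a polynomial that vanishes on $Z$. By Lemma~\ref{lem:Z}, the power sums $P^{(0)}$ lie on $Z$. So $f(P^{(k)})=0$ for all $k$, by Proposition~\ref{prop:transport}.

Let $P^{\operatorname{cl}}(x)\in\mathcal P\otimes\C[x]$ be the power sums of $\Hev_{S^1}(M)$ with the cup product. Reducing modulo $\Lambda_+$ and using Lemma~\ref{lem:C}(3), we find that
$$f\big(P^{\operatorname{cl}}(x_1+\dots+x_k)\big)=0\quad\text{in }R_k .$$
Since $(x_1+\dots+x_k)^k=k!\,x_1\cdots x_k\neq0$, the homomorphism $\C[x]\to R_k$ has kernel $(x^{k+1})$. Hence the polynomial $f(P^{\operatorname{cl}}(x))$ is divisible by $x^{k+1}$ for every $k$, and so it is zero. In particular, $P^{\operatorname{cl}}(1)$ lies on $Z$.

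By the localization theorem, restriction to the fixed set induces an isomorphism of algebras
$$\Hev_{S^1}(M)/(x-1)\simeq\Hev(F_1)\times\dots\times\Hev(F_r).$$
Each factor is local, because $F_i$ is connected. So by Lemma~\ref{lem:Z}, the partition $\bp(M)$ refines $(\dim\Hev(F_1),\dots,\dim\Hev(F_r))$. Grouping the local factors of $\QH(M)$ accordingly gives the algebras $\mathcal A_i$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:RC}]
By Theorem~\ref{MainThm}, the algebra $\QH(M)$ has no non-zero nilpotent elements. Hence $\pt*_t\pt\neq0$. By \eqref{eq:product}, some invariant $\langle\pt,\pt,\alpha_3,\dots,\alpha_n\rangle_A$ with even insertions is non-zero. By a theorem of Lu \cite{Lu}, see also \cite[\S1]{Usher}, the existence of such an invariant implies that the Hofer-Zehnder capacity of $M$ is at most $\omega(A)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:QM}]
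By \cite[Theorem 1.1]{FOOO}, see also \cite{Usher}, it is enough to find $\mathfrak b\in\Hev(M)\otimes\Lambda_+$ such that the algebra $(H^*(M)\otimes\Lambda,*_{\mathfrak b})$ has $\Lambda$ as a direct factor.

Let $Z'$ be the union of the varieties $Z_{\mathbf q}$, where $\mathbf q$ has fewer parts than $\bp(M)$. By Lemma~\ref{lem:Z}, there is a polynomial $f$ that vanishes on $Z'$ such that the series $f(P^{(0)})\in\Lambda_0[[t]]$ is not zero. This series converges on $\Lambda_+^N$ and does not vanish identically there; let $\mathfrak b$ be a point where it is non-zero. The type of $(\Hev(M)\otimes\Lambda,*_{\mathfrak b})$ is refined by $\bp(M)$ and has at least as many parts, so it equals $\bp(M)$. By Theorem~\ref{MainThm}, one of its parts is $1$. Thus there is an idempotent $e\neq0$ with $e*_{\mathfrak b}(\Hev(M)\otimes\Lambda)=\Lambda e$.

It remains to check that $e$ annihilates the odd cohomology. Otherwise, by Poincar\'e duality, there are odd classes $\alpha$ and $\beta$ in the image of $e$ with $\int_M\alpha\beta\neq0$. Then $\alpha*_{\mathfrak b}\beta$ is a non-zero element of the field $\Lambda e$. But its square is zero by graded commutativity, which is impossible.
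\end{proof}

\section{Proof of Theorem~\ref{ProjThm}}\label{sec:proj}

In this section, $M$ is a smooth projective variety with a $\C^\times$-action, and $\omega$ is an $S^1$-invariant K\"ahler form. The circle action is then Hamiltonian. We use the algebraic virtual classes, which give the same invariants as the symplectic ones \cite{LT}. The plan is to degenerate the equivariant quantum product of $M$ to the quantum product of the fixed set.

Let $\Gamma\subset\R_{\geq0}$ be the monoid generated by the areas of curves in $M$; it meets every bounded set in a finite set. All the structure constants below are series in $T^\lambda$, for $\lambda\in\Gamma$, and in the formal coordinates. By their \textbf{coefficients} we mean the coefficients of the monomials in these variables.

\begin{proof}[Proof of Theorem~\ref{ProjThm}]
Let $Z:=Z_{\bp(M)}$. We exhibit a sequence of algebras whose power sums lie on $Z$.

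\smallskip
\emph{Step 1: the equivariant product.}
Consider the equivariant big quantum product of $M$ \cite{Givental} at $t=\sum_at^a\phi_a$. Its coefficients lie in $\C[x]$. The stable maps to $E_k$ of degree zero over $(S^2)^k$ form the bundle associated to $\mathcal Q_k$ whose fiber is the space of stable maps to $M$, and their virtual class is the one induced by the equivariant virtual class. Hence $C^{(k)}_a$ is obtained from the equivariant product by setting $x=x_1+\dots+x_k$. As in the proof of Theorem~\ref{MainThm}, Proposition~\ref{prop:transport} now implies that the power sums of the equivariant product lie on $Z$.

Invert $x$. By the localization theorem, we may replace the $\phi_a$ by the union of homogeneous bases of the spaces $\Hev(F_i)$. Let $s=(s_1,\dots,s_r)$, with $s_i\in\Hev(F_i)$, be the corresponding formal parameter. The coefficients now lie in $\C[x^{\pm1}]$, and the power sums still lie on $Z$.

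\smallskip
\emph{Step 2: removing the curves that leave the fixed set.}
Let $\varpi$ be an equivariant extension of $[\omega]$, and write $\varpi|_{F_i}=[\omega|_{F_i}]+h_ix$ with $h_i\in\R$. Let $\eta$ be the localized class whose restriction to $F_i$ is $h_ix$. Replace $s$ by $s+\sigma\eta$, where $\sigma$ is a new formal variable.

Let $\pi$ denote the universal curve over $\Mbar_{0,n}(M,A)$, where $n\geq3$, and let $\ev$ be the universal map. The virtual class and the class $\kappa:=\pi_*\ev^*\eta$ pull back under the maps that forget a marked point. Hence $m$ additional insertions of $\eta$ multiply the integrand by $\kappa^m$, and our substitution multiplies it by $e^{\sigma\kappa}$.

The class $\kappa$ has degree zero. So on a connected component $\Phi$ of the fixed locus of $\Mbar_{0,n}(M,A)$ it is the sum of a number $\delta_\Phi$ and a nilpotent class. Here $\delta_\Phi=\int_\Sigma u^*\eta$ for any stable map $u\colon\Sigma\to M$ in $\Phi$. An irreducible component of $\Sigma$ that maps into the fixed set contributes zero to this integral. Any other component is a sphere on which a cover of the circle acts with two fixed points. The classes $\eta$ and $\varpi$ agree at these points, so by localization the component contributes its area. Therefore $\delta_\Phi\geq0$, with equality exactly if $u$ maps into a fixed component.

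By the virtual localization formula \cite{GP}, each invariant is a finite sum of integrals over the components $\Phi$. Thus the coefficients of the product at $s+\sigma\eta$ lie in the subring
$$\bigoplus_{\delta\geq0}e^{\delta\sigma}\,\C[x^{\pm1}][\sigma]\ \subset\ \C[x^{\pm1}][[\sigma]].$$
Apply the ring homomorphism from this subring to $\C[x^{\pm1}]$ that sends $\sigma$, and every summand with $\delta>0$, to zero. Only the components with $\delta_\Phi=0$ survive. These make up the spaces $\Mbar_{0,n}(F_i,B)$, with their usual virtual classes, and their virtual normal bundles are $R\pi_*\ev^*\mathcal N_i$, where $\mathcal N_i$ is the normal bundle of $F_i$. The resulting algebra is therefore the product over $i$ of the algebras $(\Hev(F_i),*^{\operatorname{tw}}_{s_i})$ defined by the twisted invariants and the twisted pairing
$$\int_{[\Mbar_{0,n}(F_i,B)]^{\operatorname{vir}}}\frac{\prod_j\ev_j^*\alpha_j}{e_{S^1}(R\pi_*\ev^*\mathcal N_i)}\qquad\text{and}\qquad\int_{F_i}\frac{\alpha\beta}{e_{S^1}(\mathcal N_i)} .$$
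Its power sums lie on $Z$.

\smallskip
\emph{Step 3: removing the twist.}
Let $\mathcal N_i=\bigoplus_{w\neq0}\mathcal N_{i,w}$ be the weight decomposition. By Riemann-Roch, $R\pi_*\ev^*\mathcal N_{i,w}$ has rank $\operatorname{rank}\mathcal N_{i,w}+c_1(\mathcal N_{i,w})(B)$. Hence the term of class $B$ in a structure constant of $*^{\operatorname{tw}}_{s_i}$ equals
$$\nu_i(B):=\prod_w(wx)^{-c_1(\mathcal N_{i,w})(B)}$$
times the sum of the corresponding term of $*_{s_i}$ and terms that involve only negative powers of $x$.

We claim that the power sums still lie on $Z$ after we divide each term by $\nu_i(B)$. Let $s_i'$ be the degree two part of $s_i$. By the divisor equation, the term of class $B$ depends on $s_i'$ only through the factor $e^{s_i'(B)}$. So if $f$ vanishes on $Z$, then the value of $f$ on the power sums has the form
$$\sum_{\mathbf B=(B_1,\dots,B_r)}T^{\sum_i\omega(B_i)}\,e^{\sum_is_i'(B_i)}\,f_{\mathbf B},$$
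where $f_{\mathbf B}$ does not depend on $T$ or on the $s_i'$. Each power of $T$ occurs for finitely many $\mathbf B$, and distinct exponentials are linearly independent. Since the sum is zero, every $f_{\mathbf B}$ is zero. As $\nu_i$ is multiplicative in $B$, the division only multiplies $f_{\mathbf B}$ by $\prod_i\nu_i(B_i)^{-1}$. This proves the claim.

After the division, the coefficients lie in $\C[x^{-1}]$. Setting $x^{-1}=0$, we conclude that the power sums of $\prod_i(\Hev(F_i),*_{s_i})$ lie on $Z$. Over an algebraic closure of the fraction field of $\Lambda[[s]]$, the type of this algebra is the union of the $\bp(F_i)$. The theorem now follows from Lemma~\ref{lem:Z}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:one}]
Let $M$ have genus $g$, and choose a circle with the same fixed set as the torus. Since the complexity is one, each fixed component is a point or a surface. In the latter case it is a reduced space, and so has genus $g$.

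If $g=0$, the fixed components are points and spheres. Then $H^{2,0}(M)=0$ by \cite{CS}, and so $M$ is projective by Kodaira's theorem. The circle action extends to a holomorphic $\C^\times$-action, which is algebraic because it has a fixed point. Points and spheres are semisimple, so $M$ is semisimple by Theorem~\ref{ProjThm}.

If $g>0$, then $H^1(M)\neq0$, because $M$ has the same fundamental group as its reduced spaces \cite{Li}. Choose odd classes $\alpha$ and $\beta$ with $\int_M\alpha\beta\neq0$. As observed in \cite{HMT}, the class $\alpha*_t\beta$ is then a non-zero element of $\QH(M)$ whose square is zero. Hence $M$ is not semisimple.
\end{proof}

\end{document}
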